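\documentclass[letterpaper,11pt]{article}
\usepackage{latexsym,amssymb,amsmath}
\usepackage{fullpage}

\newcommand{\ceil}[1]{\left\lceil #1 \right\rceil}
\newcommand{\pre}{\operatorname{pre}}
\newcommand{\suf}{\operatorname{suf}}

\newenvironment{proof}{\noindent {\bf Proof:}}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{Finding the $k$ Smallest Spanning Trees in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the $k$ smallest spanning trees of a weighted graph with $n$ vertices and $m$ edges can be found in $O(m+k)$ expected time, which is optimal. Given a minimum spanning tree (MST), a deterministic version runs in $O(m\log\alpha(m,n)+k\log\alpha(k,k))$ time, where $\alpha$ is the inverse-Ackermann function. The best previous bound we know of, due to Eppstein, Galil, Italiano, and Nissenzweig, spends $O(\min\{n,k\}^{1/2})$ time per tree.

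Both bounds come from a deterministic reduction of the problem to MST {\em sensitivity analysis} on instances of total size $O(m+k)$.
\end{abstract}

\section{Introduction}\label{sect:intro}

{\em Sensitivity analysis} reports, for every edge of a graph, the cheapest exchange that moves the edge into or out of the minimum spanning tree. Pettie~\cite{Pet15} used a split-findmin structure to find all these exchanges in $O(m\log\alpha(m,n))$ time. He also showed, by alternately sparsifying and condensing the graph, that the task is no harder than computing an MST. Sensitivity analysis sees only trees that are one exchange away from the optimum. We show that it nevertheless suffices for finding the $k$ {\em smallest spanning trees}, for any $k$, with a constant amount of work per tree.

This problem goes back at least to Gabow's paper of 1977~\cite{G77}. The fastest algorithms for it maintain the best exchange in a dynamic data structure. To our knowledge their cost of $O(\min\{n,k\}^{1/2})$ per tree~\cite{EGIN97} has not been improved since the 1990s. For the analogous problem on paths, Eppstein~\cite{Epp98} achieved constant time per solution, and it has been open whether spanning trees admit the same bound.

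We prove that they do. Our algorithm finds the $k$ smallest spanning trees in $O(m+k)$ expected time. Sensitivity analysis is the only step, apart from finding the MST, that is not deterministic and linear. With Pettie's algorithm in that role we get a deterministic bound of $O(m\log\alpha(m,n)+k\log\alpha(k,k))$, given the MST.\footnote{Logarithms in time bounds are taken to be at least 1.} If the trees are wanted in order, sorting them gives $O(m+k\log k)$ expected time. The extra term cannot be avoided in general, since ranking the spanning trees of a $k$-cycle sorts its edge weights.

We use no dynamic graph structure. We arrange all spanning trees in a hierarchy in which a tree's children are one exchange away from it and its grandchildren two. A list of the light grandchildren tells each child which few edges it must keep. To produce such lists we alternate between the two halves of sensitivity analysis, discarding non-tree edges and contracting tree edges. As in the sparsify-and-condense recursion of~\cite{Pet15}, the instances shrink geometrically. Whenever one fails to shrink, we charge it to solutions that have already been found.

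Several ingredients are older. Partitioning solutions by forcing edges in and out is due to Lawler~\cite{Law72} and Gabow~\cite{G77}. Shrinking the graph to its $O(k)$ most sensitive edges is due to Eppstein~\cite{Epp92}. We rely on Frederickson's heap selection~\cite{F93}, and the last step of Theorem~\ref{thm:two} is a simple case of Eppstein's path heaps~\cite{Epp98}.

\paragraph{Organization.}
Section~\ref{sect:problems} defines the problems involved and states the results we quote. Section~\ref{sect:trees} defines {\em two-swap selection} and uses it to find the $k$ smallest spanning trees. Section~\ref{sect:two} reduces two-swap selection to sensitivity analysis.

\subsection{The Problems}\label{sect:problems}

\begin{description}
\item[$k$ Smallest Spanning Trees.]
The input is a connected multigraph $G$ with real edge weights $w$, and an integer $k$. We must output $k$ distinct spanning trees, none heavier than any omitted tree, or all trees if there are fewer than $k$. As usual the output is implicit. One tree is an MST. Every other is given by its weight, a pointer to another output tree, and the exchange of two edges that turns that tree into this one. In our output the pointers lead to the MST in fewer than $n$ steps.

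We quote the earlier bounds without their additive terms that are near-linear in $m$. Gabow~\cite{G77} obtained $O(km\alpha(m,n))$, and Katoh, Ibaraki, and Mine~\cite{KIM81} obtained $O(km)$. These were followed by $O(k^2\sqrt m)$~\cite{F85}, $O(k^2)$~\cite{Epp92}, $O(k\min\{m,k\}^{1/2})$~\cite{F97}, and $O(k\min\{n,k\}^{1/2})$~\cite{EGIN97}. For planar graphs Frederickson~\cite{F97} achieved $O(n+k\log^3 n)$ in total. See~\cite{Epp15} for a survey. The recent dynamic MST structure with polylogarithmic worst-case update time~\cite{MPY26} may well speed up these methods, but it would still leave a polylogarithmic cost per tree. Constant time per tree was known for listing {\em all} spanning trees without regard to weight~\cite{KR95,STU97}.

\item[MST Sensitivity Analysis.]
We are given a tree and a set of paths in it, each specified by its endpoints. The {\em size} of the instance is the number of edges plus the number of paths. There are two halves to the problem.
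\begin{enumerate}
\item[(a)] Given values on the edges, find the least edge on each path.
\item[(b)] Given values on the paths, find the least path through each edge.
\end{enumerate}
This is the usual problem, with each non-tree edge represented by the tree path between its endpoints and with the sign reversed in (a). Half (a) takes deterministic linear time~\cite{Kom85,DRT92}. On an instance of size $m$ with $n$ vertices, half (b) takes $O(m)$ expected time~\cite{DRT92} or $O(m\log\alpha(m,n))$ deterministic time~\cite[Theorem 2]{Pet15}. These algorithms are always correct and access the values only by comparing them.

\item[Minimum Spanning Tree.]
An MST can be found in $O(m)$ expected time~\cite{KKT95} or in $O(m\alpha(m,n))$ deterministic time~\cite{Chaz00}.

\item[Heap Selection.]
In a rooted tree of bounded degree, no node has a smaller key than its parent. Frederickson~\cite{F93} showed that the $N$ smallest keys can be found deterministically in $O(N)$ time; see~\cite{KKZZ19} for a simpler algorithm. Only $O(N)$ nodes are accessed, each after its parent, so the tree may be generated on demand. We also use linear time selection in an unordered list~\cite{BFPRT73}.
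\end{description}

\paragraph{Work and Ties.}
We use a RAM with $O(\log(m+k))$-bit words, on which weights can be added, subtracted, and compared. A procedure does $O(t)$ {\em work} if it is deterministic and runs in $O(t)$ time, except for calls to sensitivity analysis on instances of total size $O(t)$.

Number the edges of $G$, putting those of the given MST last, and add $\epsilon^i$ to the weight of the $i$th edge, where $\epsilon>0$ is infinitesimal. The given tree becomes the unique MST, and distinct spanning trees get distinct weights. Signed sums of $O(1)$ such weights can be compared in $O(1)$ time. From now on {\em weight} means perturbed weight. When we must compare trees that are far apart we use their unperturbed weights, which we call {\em true weights} and which may tie.

\section{Spanning Trees \& Two-Swap Selection}\label{sect:trees}

Let $H$ be a connected minor of $G$, with MST $T$. We identify a spanning tree of $H$ with the spanning tree of $G$ obtained by adding the contracted edges. We write $|H|$ for the number of edges of $H$.

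For $f\notin T$ let $C(f)$ be the path in $T$ between the endpoints of $f$. A {\em swap} is a pair $\sigma=(e,f)$ with $e\in C(f)$. Its {\em cost} is $w(f)-w(e)>0$, its two edges are {\em partners}, and $T_\sigma=T-e+f$. For any edge $g$ let $\rho(g)$ be the least cost of a swap containing $g$, or $\infty$ if there is none. One sensitivity analysis computes $\rho$.

A spanning tree $B$ {\em flips} the edges of $B\triangle T$, and its {\em distance} from $T$ is $|B\setminus T|$. To {\em freeze} an edge is to contract it if it is in $T$ and to delete it otherwise. Freezing preserves the MST, and it preserves the swaps among the remaining edges. The following fact is standard.

\begin{lemma}\label{lem:exchange}
Let $R\subseteq T$ and let $F$ be a set of $|R|$ non-tree edges. Then $B=(T\setminus R)\cup F$ is a spanning tree if and only if the $R\times F$ matrix with entries $[e\in C(f)]$ is nonsingular over $GF(2)$. In that case $R\cup F$ can be partitioned into swaps, whose costs sum to $w(B)-w(T)$.
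\end{lemma}

\begin{proof}
Over $GF(2)$, the columns of $T$ are a basis for the column space of the incidence matrix, and the column of $f$ is the sum of the columns of $C(f)$. This gives the first claim. A nonzero term of the determinant gives the partition.
\end{proof}

In particular, a tree that flips $g$ weighs at least $w(T)+\rho(g)$.

For a set $A$ of edges, an {\em $A$-tree} is a spanning tree that flips at least one edge of $A$. The {\em two-swap selection} problem is, given $H$, $T$, $A$, and an integer $W$, to list the $W$ lightest $A$-trees at distance at most two from $T$, or all of them if there are fewer. Each tree is represented by the edges it flips. Theorem~\ref{thm:two} in Section~\ref{sect:two} solves this problem with $O(|H|+W)$ work.

\subsection{A Hierarchy of Spanning Trees}\label{sect:hierarchy}

Order the edges of $H$ by increasing $\rho$, breaking ties by edge number. The {\em leader} of a swap is the later of its two edges. For a swap $\sigma=(e,f)$ with leader $g$, define the minor $H_\sigma$ by three operations:
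\begin{enumerate}
\item[(i)] freeze every edge later than $g$;
\item[(ii)] freeze every partner of $g$ whose swap with $g$ is cheaper than $\sigma$;
\item[(iii)] contract $f$ and delete $e$.
\end{enumerate}

\begin{lemma}\label{lem:partition}
Every spanning tree $B\ne T$ of $H$ is a spanning tree of $H_\sigma$ for exactly one swap $\sigma$. The MST of $H_\sigma$ is $T_\sigma$, and the distance of $B$ from $T_\sigma$ is one less than its distance from $T$.
\end{lemma}

\begin{proof}
By definition, $B$ is a spanning tree of $H_\sigma$ exactly when the leader $g$ of $\sigma$ is the last edge flipped by $B$, and $\sigma$ is the cheapest swap joining $g$ to another flipped edge. Such a swap exists by Lemma~\ref{lem:exchange}, and it is unique. The tree $T_\sigma$ meets this condition. For any $B$ that meets it, the partition of Lemma~\ref{lem:exchange} puts $g$ in a swap that is no cheaper than $\sigma$, so $w(B)\ge w(T_\sigma)$. Finally, $B\setminus T_\sigma=(B\setminus T)-f$.
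\end{proof}

Applying Lemma~\ref{lem:partition} recursively arranges the spanning trees of $H$ in a rooted {\em hierarchy}, in which each appears once. Each node $\nu$ has a minor $H_\nu$ and is identified with its MST $T_\nu$. The children of $\nu$ are the trees of $H_\nu$ at distance one from $T_\nu$, and its grandchildren are those at distance two. We cannot afford to build these minors, so we build only their most sensitive parts.

Let $H[\theta]$ be $H$ with all edges frozen except those whose $\rho$-value is finite and at most $\theta$. If $g$ remains then so does its cheapest partner, whose $\rho$-value is at most $\rho(g)$. Hence the remaining edges keep their $\rho$-values and their order.

A {\em window} of $\nu$ is a pair $(X,A)$ such that, for some $\theta'<\theta''$,
\[
X=H_\nu[\theta''] \qquad\mbox{and}\qquad A=\{g\in X \,:\, \rho(g)>\theta'\}\ne\emptyset .
\]
The $A$-trees of $X$ are exactly the trees of $H_\nu$ whose last flipped edge is in $A$. These are the children $T_\sigma$ whose leader is in $A$, together with all their descendants. For such $\sigma$ we have $X_\sigma=(H_\nu)_\sigma$, because the edges missing from $X$ are frozen by (i) in any case. Thus a window contains everything needed to generate its $A$-trees, however heavy they may be.

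\subsection{The $k$ Smallest Trees in Linear Time}\label{sect:algorithm}

We describe the computation as a finite rooted tree of {\em tasks}. A task has a {\em key} and a positive integer {\em size}. Running a task takes work linear in its size and creates its children, whose number is at most linear in its size. No child has a smaller key than its parent.

\begin{lemma}\label{lem:tasks}
Given $N$, we can find with $O(N)$ work a value $\tau\le\infty$ such that the tasks with key less than $\tau$ have total size less than $N$ and, unless $\tau=\infty$, those with key at most $\tau$ have total size at least $N$.
\end{lemma}

\begin{proof}
Represent a task of size $s$ by a chain of $s$ nodes carrying its key. When the successor of the last node is requested, run the task. Arrange the first nodes of its children's chains in a binary heap, in linear time, and hang this heap from the last node. The result is a heap-ordered tree of degree at most three, which we pad with nodes of key $\infty$. Let $\tau$ be its $N$th smallest key, found by heap selection. Ties can be broken by order of creation. A task is run only after its whole chain has been accessed, so the tasks that are run have total size $O(N)$.
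\end{proof}

We begin with Eppstein's reduction~\cite{Epp92}. Compute $\rho$ in $G$, let $\theta$ be its $2k$th smallest value ($\infty$ if $m<2k$), and let $G_0=G[\theta]$. Distinct swaps have distinct costs, so a finite value of $\rho$ is shared by at most two edges. Hence $|G_0|\le 2k+1$. If $\theta<\infty$ there are at least $k$ swaps of cost at most $\theta$. It follows that the $k$ lightest trees of $G$ are trees of $G_0$. We work in the hierarchy of $G_0$, and we may assume that $G_0$ has an edge.

There are two kinds of task, and all keys are true weights. A {\em tree task} records one spanning tree, as a swap and a pointer to its parent in the hierarchy. It has size 1 and no children, and its key is the true weight of the tree. The other tasks are the {\em passes} $0,1,2,\ldots$ over a window $(X,A)$. Pass $i$ has size
\[
W_i=2^i\ceil{|X|/8}
\]
and proceeds as follows. We put $L_{-1}=\emptyset$ and $K_{-1}(\sigma)=\emptyset$.

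\begin{description}
\item[Step 1.] By two-swap selection, compute the list $L_i$ of the $W_i$ lightest $A$-trees of $X$ at distance at most two. Let $\theta_i$ be the largest weight in $L_i$ if $|L_i|=W_i$, and $\infty$ otherwise.

\item[Step 2.] Group the trees of $L_i$ at distance two by their parents $T_\sigma$ in the hierarchy. Let $K_i(\sigma)$ be the set of edges in which some tree of the group differs from $T_\sigma$.

\item[Step 3.] Create the following children, in this order.
\begin{enumerate}
\item[3.1] A tree task for each tree of $L_i\setminus L_{i-1}$ at distance one.
\item[3.2] For each $\sigma$ with $K_i(\sigma)\ne K_{i-1}(\sigma)$, pass 0 over $(X',A')$. Here $X'$ is $X_\sigma$ with all edges outside $K_i(\sigma)$ frozen, and $A'=K_i(\sigma)\setminus K_{i-1}(\sigma)$. This child inherits the key of the current pass. We say that the current pass {\em opens} $(X',A')$.
\item[3.3] If $|L_i|=W_i$, pass $i+1$ over $(X,A)$. Its key is the true weight of the heaviest tree in $L_i$.
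\end{enumerate}
\end{description}

The root task is pass 0 over $(G_0,E(G_0))$. Its key is the true weight of the MST, and it creates one extra tree task, for the MST, as its first child.

\begin{lemma}\label{lem:passes}
These rules define a tree of tasks, with exactly one tree task for each spanning tree of $G_0$. The task for a tree in $L_i$ is a child of one of the passes $0,\ldots,i$, or a descendant of a pass created by them in Step 3.2. The windows opened by pass $i$ have at most $2(W_i-1)$ edges in total.
\end{lemma}

\begin{proof}
{\em Correctness.} Let $(X,A)$ be a window of $\nu$, let $\sigma$ be a swap whose leader is in $A$, and let $\rho_\sigma$ denote $\rho$ in $X_\sigma$. The swaps of $X_\sigma$ correspond to the children of $T_\sigma$, and these are $A$-trees at distance two. The list $L_i$ contains those of weight at most $\theta_i$. Therefore
\begin{equation}\label{eq:K}
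K_i(\sigma)=\{g\in X_\sigma \,:\, \rho_\sigma(g)<\infty \mbox{ and } w(T_\sigma)+\rho_\sigma(g)\le\theta_i\}.
\end{equation}
So each pair $(X',A')$ is a window of $T_\sigma$.

We claim that the sets $A$ in the windows of any node $\nu$ partition the edges of $H_\nu$ with finite $\rho$-value. This holds at the root. If it holds for $\nu$, then each swap $\sigma$ of $H_\nu$ has its leader in exactly one window. The passes over that window continue until every $A$-tree at distance at most two has been listed. Hence $T_\sigma$ gets exactly one tree task, and by (\ref{eq:K}) the claim holds for $T_\sigma$.

Now let $B\in L_i$. If $B$ is at distance one, its task is created by one of the passes $0,\ldots,i$. Otherwise $B$ is a child of some $T_\sigma$, and both edges of its swap lie in $K_i(\sigma)$. Its leader then lies in a window opened by one of those passes, as required.

For the order of the keys, we show that the key of pass 0 over a window is at most the true weight of each of its $A$-trees. This is clear at the root. Suppose pass $i$ over $(X,A)$ opens $(X',A')$. Every $A'$-tree is an $A$-tree, which settles the case $i=0$. If $i\ge1$, an $A'$-tree flips an edge of $X_\sigma$ outside $K_{i-1}(\sigma)$. By (\ref{eq:K}) and Lemma~\ref{lem:exchange} it weighs more than $\theta_{i-1}$, which settles this case too. The keys given in Steps 3.1 and 3.3 are true weights of $A$-trees, and for $i\ge1$ these trees weigh more than $\theta_{i-1}$. So no child has a smaller key than its parent.

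The parent of a listed tree at distance two is a lighter $A$-tree, so it is listed as well. Thus at most $W_i-1$ listed trees are at distance two. Each contributes two edges to one set $K_i(\sigma)$, which gives the last claim.

{\em Running time.} Since $|X|\le 8W_i$, Step 1 takes $O(W_i)$ work by Theorem~\ref{thm:two}. For Step 2 we number the edges of $X$ locally and compute $\rho$. We also root its MST $T$ and compute preorder intervals, after which $e\in C(f)$ can be tested in constant time. The parent of a listed tree is then found in constant time from its four flipped edges, as in the proof of Lemma~\ref{lem:partition}. Radix sorting forms the groups and matches them with the records passed on by pass $i-1$.

To build $X'$ we freeze all edges of $X$ outside $K_i(\sigma)\cup\sigma$ and then apply (iii). For this we need, for each endpoint of each kept edge, the nearest kept tree edge above it, if any. One depth-first search of $T$ answers these queries for all $\sigma$. It maintains a stack for each $\sigma$, and while it is below a tree edge it holds that edge on the stack of every $\sigma$ that keeps it. The time is $O(|X|+W_i)$.
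\end{proof}

Call a set $U$ of tasks {\em closed} if it has two properties. It contains the parent of each of its non-root members, and whenever it contains pass $i\ge1$ over a window, it contains the tasks of all trees in $L_{i-1}$.

\begin{lemma}\label{lem:closed}
A closed set containing $t$ tree tasks has total size $O(k+t)$.
\end{lemma}

\begin{proof}
Let $x$ be the total number of edges in the windows whose pass 0 is in $U$. Let $y$ be the total size of the other passes in $U$.

If the last pass in $U$ over some window is pass $i\ge1$, then $W_1+\cdots+W_i<4W_{i-1}=4|L_{i-1}|$, and the trees of $L_{i-1}$ all have their tasks in $U$. A tree is listed by at most one window of its parent and one window of its grandparent, and by no other. Hence $y\le 8t$.

Every window counted in $x$, other than the first, was opened by a pass in $U$. By Lemma~\ref{lem:passes}, pass 0 over $(X,A)$ opens windows with at most $2(W_0-1)\le|X|/4$ edges, and any later pass opens windows with at most twice its size in edges. Thus
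\[
x\le |G_0|+x/4+2y .
\]
So $x=O(k+t)$, and the total size is at most $x+y+t$.
\end{proof}

\begin{theorem}\label{thm:main}
Given an MST of $G$, the $k$ smallest spanning trees can be found with one sensitivity analysis of $G$, $O(m)$ further time, and $O(k)$ work. In particular they can be found in $O(m+k)$ expected time, including the computation of the MST. Given the MST, they can be found deterministically in $O(m\log\alpha(m,n)+k\log\alpha(k,k))$ time.
\end{theorem}

\begin{proof}
{\em The Algorithm.} Build $G_0$. Let $\tau^*$ be the $k$th smallest true weight of a spanning tree, or $\infty$ if there are fewer than $k$ trees. For any $\tau$ the tasks with key less than $\tau$ form a closed set, since no tree in $L_{i-1}$ has true weight above the key of pass $i$. By Lemma~\ref{lem:closed} we can therefore fix $N=O(k)$ so that the tasks with key less than $\tau^*$ have total size less than $N$.

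Apply Lemma~\ref{lem:tasks} with this $N$. The value $\tau$ it returns is at least $\tau^*$. Run all tasks with key less than $\tau$. If they include at least $k$ tree tasks, then $\tau^*$ is the $k$th smallest key among those. Otherwise $\tau^*=\tau$. In both cases we know $\tau^*$ and all $k'<k$ trees of true weight less than $\tau^*$. If $\tau^*=\infty$ we are done.

It remains to find $k-k'$ trees of true weight exactly $\tau^*$. Search the tasks with key at most $\tau^*$ depth first, taking children in the order of Step 3, and stop when $k$ tree tasks have been visited. At least $k-k'$ of them have key $\tau^*$. We output the first $k-k'$ of these, together with the $k'$ lighter trees.

{\em Analysis.} The output consists of $k$ smallest trees. It contains the parent of each of its trees other than the MST. Indeed, a parent is no heavier than its child, and the search visits the task for $T_\sigma$ before any window of $T_\sigma$. By Lemma~\ref{lem:partition} the depth of a tree in the hierarchy is its distance from the MST, which is less than $n$.

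When the search reaches pass $i$ over a window, it has finished with all other children of passes $0,\ldots,i-1$. The trees of $L_{i-1}$ have true weight at most $\tau^*$, so by Lemma~\ref{lem:passes} their tasks have been visited. The visited set is therefore closed, and it has total size $O(k)$ by Lemma~\ref{lem:closed}. Thus everything after the construction of $G_0$ takes $O(k)$ work.

Every sensitivity analysis after the first has size $O(k)$, so it costs $O(\log\alpha(k,k))$ per edge and path deterministically, or $O(1)$ in expectation. The answers to these calls do not depend on the random choices. Hence neither does the sequence of calls, and the expected times add up.
\end{proof}

\section{Two-Swap Selection with Linear Work}\label{sect:two}

We first select single swaps, in a slightly more general form. Suppose each edge $e$ of a tree has a value $a(e)$, and each path $q$ in a given collection has a value $b(q)$. A {\em pair} is an $(e,q)$ with $e\in q$, and its key is $a(e)+b(q)$. We can exclude an edge by contracting it and a path by deleting it.

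\begin{lemma}\label{lem:pairs}
In an instance of size $s_0$ whose pairs have distinct keys, the $W$ smallest pairs (or all pairs, if there are fewer) can be found with $O(s_0+W)$ work.
\end{lemma}

\begin{proof}
{\em The Algorithm.} We define a tree of tasks. A pair is a task of size 1 with no children. An instance is a task whose size is the size of the instance, and whose key is a lower bound on the keys of its pairs. The root is the given instance, with key $-\infty$.

Call edges and paths {\em elements}. To run an instance, use both halves of sensitivity analysis to find the smallest pair containing each element $z$, and let $\mu(z)$ be its key. Exclude the elements that are in no pair, and let $s$ be the remaining size. If $s\le16$, create a task for every pair and stop.

Otherwise let $\theta$ be the $\ceil{s/8}$th smallest value of $\mu$. Call $z$ {\em light} if $\mu(z)\le\theta$ and {\em heavy} if not. Let $P$ be the set consisting of the smallest pair of each light element. Both elements of a pair in $P$ are light. Create a task for each pair in $P$, and divide the other pairs among three instances, omitting any of size zero.
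\begin{enumerate}
\item[$I_1$:] The light edges and the light paths, where for each $(e,q)\in P$ the path $q$ is cut by removing $e$ from it. The pieces inherit the value and the name of $q$. This task inherits the current key.
\item[$I_2$:] All edges and the heavy paths. This task has key $\theta$.
\item[$I_3$:] The heavy edges and the light paths. This task has key $\theta$.
\end{enumerate}
Every pair in $I_2$ or $I_3$ has a heavy element, so its key exceeds $\theta$. The three instances take linear time to build. To cut the paths, root the tree, bucket sort $P$ by the depth of the edge, and use ancestor tests to see which end of its path each edge lies above. Since $P\ne\emptyset$, the tree of tasks is finite, and every pair appears in it exactly once.

{\em Analysis.} A value of $\mu$ is shared by at most two elements. So the number $\ell$ of light elements satisfies
\[
s/8\le\ell\le s/8+2\le s/4, \qquad\mbox{and}\qquad \ell/2\le|P|\le\ell .
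\]
Hence $I_1$ has size at most $\ell+|P|\le s/2$, while $I_2$ and $I_3$ each have size at most $s\le16|P|$.

Fix $\tau$. Let $t$ be the number of pairs with key at most $\tau$, and let $Z$ be the total size of the instances with key at most $\tau$. Those of type $I_1$ contribute at most $Z/2$. If one of type $I_2$ or $I_3$ is counted then its key $\theta$ is at most $\tau$, so all pairs in its parent's set $P$ are counted in $t$. These sets $P$ are disjoint. Thus $Z\le s_0+Z/2+32t$, that is, $Z\le2s_0+64t$.

Apply Lemma~\ref{lem:tasks} with $N=2s_0+65W+1$. The value $\tau$ it returns is either $\infty$ or larger than the keys of $W$ pairs. Run all tasks with key less than $\tau$, and select among the pairs they produce.
\end{proof}

Two swaps do not always combine into a spanning tree, and the combinations that fail can far outnumber those that succeed. To avoid generating them, we express the relation $e\notin C(f)$ in terms of paths as well.

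\begin{lemma}\label{lem:complement}
Given $H$ and $T$, we can construct in linear time a tree $T'$ with three copies of each edge of $T$ and, for each non-tree edge $f$ that is not a loop, at most five paths in $T'$. Together these paths contain exactly one copy of each edge of $T\setminus C(f)$, exactly once, and no copy of an edge of $C(f)$.
\end{lemma}

\begin{proof}
Root $T$, identify each edge with its lower endpoint, and perform a depth-first search. Let $T'$ consist of $T$, a path listing the edges in order of discovery, and a path listing them in order of finishing, joined at one vertex.

Let $f=(u,v)$, where $u$ is discovered before $v$. Let $z$ be their least common ancestor and $y$ the child of $z$ on the way to $v$. We count a vertex as its own ancestor. An edge lies outside $C(f)$ exactly when it is an ancestor of both $u$ and $v$, or of neither. The edges of the first kind form the path from $z$ to the root. Those of the second kind fall into four disjoint classes:
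\begin{enumerate}
\item[(1)] finished before $u$ is discovered;
\item[(2)] discovered after $u$ and before $y$;
\item[(3)] finished after $y$ is discovered and before $v$ is discovered;
\item[(4)] discovered after $v$.
\end{enumerate}
Classes (2) and (4) are intervals of the discovery order, and (1) and (3) are intervals of the finishing order. All the vertices $z$ are found in linear time~\cite{HT84}. Each $y$ can then be read from the search stack when $v$ is discovered.
\end{proof}

\begin{theorem}\label{thm:two}
Two-swap selection can be performed with $O(|H|+W)$ work.
\end{theorem}

\begin{proof}
Discard all loops. An $A$-tree at distance one is a swap $(e,f)$ with $e\in A$ or $f\in A$. For each of these two cases, Lemma~\ref{lem:pairs} finds the $W$ cheapest such swaps, using $a(e)=-w(e)$ and $b(C(f))=w(f)$.

For distance two, call $(f_1,e_1,f_2,e_2)$ a {\em quadruple} if $e_1,e_2\in T$, $f_1,f_2\notin T$, and
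\begin{equation}\label{eq:quad}
e_1\in C(f_1),\qquad e_1\notin C(f_2),\qquad e_2\in C(f_2).
\end{equation}
These conditions force $e_1\ne e_2$ and $f_1\ne f_2$. They also make the matrix of Lemma~\ref{lem:exchange} triangular with unit diagonal. So flipping the four edges gives a spanning tree, whose weight exceeds $w(T)$ by the {\em cost} $w(f_1)-w(e_1)+w(f_2)-w(e_2)$. Conversely, a nonsingular $2\times2$ matrix over $GF(2)$ has exactly one diagonal consisting of ones, and its other diagonal contains a zero. Hence every tree at distance two arises from one or two quadruples.

A quadruple gives an $A$-tree exactly when one of its four positions holds an edge of $A$. We treat the four positions separately. In each case it suffices to find the $2W$ cheapest quadruples. We then merge all the lists, remove duplicate trees by radix sorting, and select the $W$ lightest.

Fix a case, and let $V_1,\ldots,V_4$ be the sets of edges allowed in the four positions. Give an element of $V_1$ or $V_3$ its weight as its value, and an element of $V_2$ or $V_4$ its negated weight. Add to the value of each element of each $V_j$ an infinitesimal of its own, of lower order than all earlier ones, so that distinct quadruples have distinct costs. Let $Q_j\subseteq V_j\times V_{j+1}$, for $j=1,2,3$, be the three relations in (\ref{eq:quad}). Each is an incidence relation between edges and paths in a tree of size $O(|H|)$. For $Q_1$ and $Q_3$ the tree is $T$, and for $Q_2$ it is given by Lemma~\ref{lem:complement}. A {\em chain} is a sequence of elements from consecutive sets $V_j$ in which neighbors are related. Its cost is the sum of its values.

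For $x\in V_j$ let $\pre(x)$ be the least cost of a chain from $V_1$ to $x$, and let $\suf(x)$ be the least cost of a chain from $x$ to $V_4$. Given $\pre$ on $V_j$, one sensitivity analysis yields $\pre$ on $V_{j+1}$, and symmetrically for $\suf$. Exclude the elements for which either value is infinite.

The cheapest quadruple through a pair $(x,y)\in Q_j$ costs $\pre(x)+\suf(y)$, and different pairs of $Q_j$ give different quadruples. Use Lemma~\ref{lem:pairs} to keep the $2W$ pairs of each $Q_j$ that minimize this sum. If a quadruple uses a pair that was not kept, then at least $2W$ other quadruples are cheaper. So the quadruples we want use only kept pairs, and there are $O(W)$ of those.

Arrange $V_1$ in a binary heap ordered by $\suf$. For each $x$, do the same with the elements $y$ such that $(x,y)$ was kept. The chains $(x_1,\ldots,x_j)$ that start in $V_1$ and use only kept pairs now form a tree of degree at most three. Its root is the least element of $V_1$. The children of a chain are obtained by replacing $x_j$ with one of its two children in the heap it was drawn from, or by appending the root of the heap of $x_j$.

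Let the key of a chain be the cost of the cheapest quadruple extending it, whether or not that quadruple uses only kept pairs. The key is computed in constant time from $\suf(x_j)$, and the keys are heap ordered. Each quadruple supplies the key of at most four chains, namely its prefixes. Therefore the $8W$ chains of smallest key include the $2W$ cheapest quadruples, and heap selection finds them in $O(W)$ time.

Every comparison in this procedure is between signed sums of $O(1)$ values, so it takes constant time. The total work is $O(|H|+W)$.
\end{proof}

The factor $\log\alpha$ in Theorem~\ref{thm:main} comes only from half (b) of sensitivity analysis. Pettie~\cite[Section 2.2]{Pet15} reduces that problem to the MST problem itself. Consequently, any deterministic linear time algorithm for either of them makes the $O(m+k)$ bound deterministic, with no change to the algorithm given here.

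\end{document}
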